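\documentclass[10pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheoremstyle{maintheorem}{}{}{\itshape}{}{\bfseries}{}{.5em}{#1\thmnote{ #3}.}
\theoremstyle{maintheorem}
\newtheorem*{mainthm}{Theorem}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\D}{\mathcal D}
\newcommand{\bt}{\beta_1^{(2)}}
\newcommand{\novq}[2]{\widehat{\Q #1}^{#2}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\RG}{RG}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\hn}{hn}

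\title[Virtual fibring with handles]{Virtual fibring with handles, rank gradient, and cost}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every infinite finitely generated virtually RFRS group has a finite-index subgroup $H$ with a map onto $\Z$ that differs from an algebraic fibration by exactly $\bt(H)$ handles, the least number possible. The case $\bt=0$ is Kielak's virtual fibring theorem. The exact statement fails for residually torsion-free nilpotent groups, but its asymptotic form holds well beyond RFRS groups: the first $L^2$-Betti number equals the rank gradient for all infinite finitely generated residually poly-$\Z$ groups, and equals the cost minus one for all infinite countable locally indicable groups.
\end{abstract}

\maketitle

\section{Introduction}

In 2018, Dawid Kielak turned Agol's virtual fibring criterion for $3$-manifolds \cite{Ago08} into a statement about abstract groups. It concerns \emph{residually finite rationally solvable} (\emph{RFRS}) groups, a class which virtually contains all virtually special groups.

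\begin{thm*}[Kielak {\cite[Theorem 5.3]{Kie20}}]
An infinite finitely generated virtually RFRS group $G$ has a finite-index subgroup admitting an epimorphism to $\Z$ with finitely generated kernel if and only if $\bt(G)=0$.
\end{thm*}

Shorter proofs were found by Jaikin-Zapirain \cite{Jai21} and Okun--Schreve \cite{OS24}, and Fisher \cite{Fis24} extended the theorem to kernels of type $\mathtt{FP}_n$ over any field; see \cite{Kie25} for a survey. These results describe what happens when $L^2$-Betti numbers vanish. We remove the vanishing assumption, and show that the value of $\bt$ measures precisely how far a RFRS group is from fibring virtually.

\begin{dfn}[Handle number]\label{handle def}
Let $H$ be a finitely generated group and let $\phi\colon H\to\Z$ be an epimorphism. The \emph{handle number} $\hn(\phi)$ is the least $k\geqslant0$ for which there exist $t\in\phi^{-1}(1)$ and a finitely generated subgroup $A\leqslant\ker\phi$ such that
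\begin{enumerate}
\item $H=\langle A,t\rangle$, and
\item the group $\langle A,tAt^{-1}\rangle$ is generated by $A$ and $k$ further elements, and also by $tAt^{-1}$ and $k$ further elements.
\end{enumerate}
\end{dfn}

One may picture $A$ as carried by a level set of a circle-valued Morse function, and $k$ as the number of $1$-handles attached to either side of it; the name is borrowed from knot theory \cite{God93}. We have $\hn(\phi)=0$ if and only if $\ker\phi$ is finitely generated, and we always have $\hn(\phi)\geqslant\bt(H)$ (Lemma~\ref{lower bound}).

\begin{mainthm}[\ref{main handles}]
Every infinite finitely generated virtually RFRS group has a finite-index subgroup $H$ and an epimorphism $\phi\colon H\to\Z$ with
\[
\hn(\phi)=\bt(H).
\]
Moreover, the subgroups $H_m=\phi^{-1}(m\Z)$ satisfy $d(H_m)=\bt(H_m)+O(1)$.
\end{mainthm}

Here $d$ denotes the minimal number of generators. It is natural to ask whether RFRS can be weakened. Fisher and Klinge \cite{FK24} set out to extend Kielak's theorem to residually \{poly-$\Z$ virtually nilpotent\} groups, as is recounted in \cite{FS26}. For finitely generated groups no such extension exists: in Theorem~\ref{example} we exhibit a two-generator residually torsion-free nilpotent group with $\bt=0$ that does not fibre virtually.

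What does extend is the asymptotic content of the theorem. The \emph{(absolute) rank gradient} of a finitely generated group $G$, introduced by Lackenby \cite{Lac05}, is
\[
\RG(G)=\inf_{[G:H]<\infty}\frac{d(H)-1}{[G:H]}.
\]
When $G$ is infinite and residually finite, results of Gaboriau \cite{Gab02} and Ab\'ert--Nikolov \cite{AN12} give
\begin{equation}\label{inequalities}\tag{$\star$}
\bt(G)\leqslant\cost(G)-1\leqslant\RG(G).
\end{equation}
The first inequality holds for all infinite countable groups, and Gaboriau asked whether it is always an equality. The same question has been asked about the second one; see \cite{EL14,DS26}. Theorem~\ref{main handles} gives equality throughout \eqref{inequalities} for virtually RFRS groups. A separate argument gives considerably more.

\begin{mainthm}[\ref{main cost}]
Every infinite countable virtually locally indicable group $G$ satisfies
\[
\cost(G)=\bt(G)+1.
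\]
\end{mainthm}

\begin{mainthm}[\ref{main rank}]
Let $G$ be an infinite finitely generated group with a finite-index subgroup that is either residually poly-$\Z$, or locally indicable and subgroup separable. Then
\[
\RG(G)=\bt(G).
\]
If $G$ is residually torsion-free nilpotent and $p$ is a prime, then the infimum defining $\RG(G)$ may be taken over normal subgroups of $p$-power index.
\end{mainthm}

The closest earlier results that we know of are the following. Poulin and Wr\'obel \cite{PW26} proved the equality $\cost=\bt+1$ for infinite one-relator groups, and for groups with finite reducible presentations without proper powers. Donoso-Echenique and Silva \cite{DS26} proved equality throughout \eqref{inequalities} for few-relator random groups, and computed the common value. Torsion-free one-relator groups are locally indicable, and few-relator random groups are virtually special, so for these groups the equalities are instances of the theorems above. For virtually RFRS groups with $\bt=0$ they follow from Kielak's theorem.

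We do not answer Gaboriau's question for arbitrary groups, since our argument needs maps from subgroups onto $\Z$. Nor do we treat all actions or all residual chains: we compute the cost of a specific class of actions, which realise the infimum. A group whose free actions have different costs has recently been announced in \cite{OAI26}.

\subsection*{The method}
Let $\D(G)$ be Linnell's skew-field. Linear algebra over $\D(G)$ lets us colour $\bt(G)+1$ of the generators black and the others red, in such a way that every red edge of the Cayley graph is a $\D(G)$-linear combination of cycles and black edges. If the coefficients were in $\Q G$, then the black generators would generate $G$. Both proofs consist of truncating the coefficients to elements of $\Q G$ and controlling the error.

For RFRS groups, Kielak's theorem on chain complexes moves the coefficients into Novikov rings of a finite-index subgroup. After truncation, every red edge can be replaced by a path whose red edges are strictly higher, and by another whose red edges are strictly lower. Hence only black edges contribute handles, and they are counted by an Euler characteristic.

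For locally indicable groups there is no single character to work with. We expand the coefficients as Laurent series with respect to a character of the subgroup that they involve, and cut the series off at a sparse family of level sets. The surviving terms lie in $\D(G)$ again, but are of lower complexity. A transfinite induction then confines the entire error to a set of edges of arbitrarily small measure (Proposition~\ref{cancellation}).

\subsection*{The tools}
The proof of Theorem~\ref{main handles} takes \cite[Theorem 5.2]{Kie20} as input, and applies Sikorav's truncation argument \cite{Sik87} relative to the black edges. The other two theorems rest on the Atiyah conjecture for locally indicable groups, proved by Jaikin-Zapirain and L\'opez-\'Alvarez \cite{JL20}. Induction on the complexity of rational expressions goes back to Hughes \cite{Hug70} and Dicks--Herbera--S\'anchez \cite{DHS04}; Section~\ref{sec expressions} is a self-contained variant of the form it takes in \cite{DHS04,JL20}. Keeping edges only near sparse level sets of a character is a familiar way of bounding cost, and replacement of edges by paths is also the method of \cite{PW26}. The last section uses ideas of Bieri--Strebel \cite{BS80}.

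\section{Preliminaries}

All groups are countable, and modules are left modules.

\subsection{Classes of groups}

A group is \emph{locally indicable} if each of its non-trivial finitely generated subgroups maps onto $\Z$. It is \emph{poly-$\Z$} if it has a finite subnormal series with infinite cyclic factors. Subgroups of poly-$\Z$ groups are poly-$\Z$, so residually poly-$\Z$ groups are locally indicable. A group is \emph{subgroup separable} if its finitely generated subgroups are closed in the profinite topology.

A group $G$ is \emph{RFRS} if it has a descending chain of finite-index normal subgroups $G=G_0\geqslant G_1\geqslant\cdots$ with trivial intersection, such that $G_{i+1}$ contains the kernel of $G_i\to H_1(G_i;\Q)$ for every $i$. Finitely generated RFRS groups are residually poly-$\Z$ by \cite[Theorem 6.3]{OS24}.

\subsection{Linnell's skew-field}

Let $\D(G)$ be the division closure of $\Q G$ in the algebra of operators affiliated with the von Neumann algebra of $G$. For $H\leqslant G$ we have $\D(H)\subseteq\D(G)$.

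\begin{thm}[Jaikin-Zapirain--L\'opez-\'Alvarez \cite{JL20}]\label{atiyah}
If $G$ is locally indicable, then $\D(G)$ is a skew-field and $\bt(G)=\dim_{\D(G)}H_1(G;\D(G))$.
\end{thm}

For such $G$ and $H\leqslant G$ we use two standard facts; see \cite{Lin93}, \cite[Chapter 10, in particular Lemma 10.69]{Luc02}, and \cite{Kie25}.
\begin{enumerate}
\item[(L1)] Elements of $G$ lying in distinct cosets $Hg$ are left linearly independent over $\D(H)$.
\item[(L2)] Let $\phi\colon H\to\Z$ be an epimorphism with kernel $N$, and let $\phi(t)=1$. Then $\D(H)$ is the Ore localisation of the twisted Laurent polynomial ring $\bigoplus_n\D(N)t^n$. It therefore embeds in the skew-field of twisted Laurent series.
\end{enumerate}
By (L2), every $c\in\D(H)$ has an expansion $c=\sum_n c_n$, where $c_n\in\D(N)t^n$ and $c_n=0$ for $n\ll0$. We call $c_n$ the \emph{term of degree $n$}.

We also use that $\bt(H)=[G:H]\,\bt(G)$ for subgroups of finite index in any group $G$, and that $\bt(G)\leqslant d(G)-1$ when $G$ is infinite; see \cite{Luc02}.

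\subsection{Cayley graphs}

Let $S\subseteq G\smallsetminus\{1\}$ be a generating set. The Cayley graph $\Gamma$ has vertex set $G$ and an edge $ge_s$ from $g$ to $gs$ for all $g\in G$ and $s\in S$. Its rational $1$-chains form the free module $C=\bigoplus_{s\in S}\Q G\,e_s$. Let $Z\leqslant C$ be the submodule of cycles.

\begin{lem}\label{paths}
If a chain $\gamma\in C$ has boundary $w-v$ for distinct vertices $v$ and $w$, then $v$ and $w$ are joined by a path made of edges in the support of $\gamma$.
\end{lem}
\begin{proof}
The coefficients of $\partial\gamma$ sum to zero on each component of the support of $\gamma$.
\end{proof}

\begin{lem}\label{black}
Let $G$ be non-trivial and locally indicable, with $\bt(G)<\infty$. There is a subset $T\subseteq S$ with $|T|=\bt(G)+1$ such that $\D(G)\otimes_{\Q G}C$ is spanned over $\D(G)$ by $Z$ and $\{e_s\mid s\in T\}$.
\end{lem}
\begin{proof}
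The module $C/Z$ is isomorphic to the augmentation ideal of $\Q G$. Since $H_0(G;\D(G))=0$, we have an exact sequence
\[
0\to H_1(G;\D(G))\to\D(G)\otimes_{\Q G}(C/Z)\to\D(G)\to0.
\]
The middle term has dimension $\bt(G)+1$ and is spanned by the images of the elements $e_s$. Choose a basis among them.
\end{proof}

Given $T$, we call an edge $ge_s$ \emph{black} if $s\in T$, and \emph{red} otherwise.

\subsection{Novikov rings}

For a character $\psi\colon H\to\R$, the \emph{Novikov ring} $\novq H\psi$ consists of the formal sums $\sum\lambda_hh$ with rational coefficients whose support meets $\psi^{-1}((-\infty,\kappa])$ in a finite set for every $\kappa\in\R$. It does not change when $\psi$ is multiplied by a positive scalar. We need the following theorem only in degree zero, and state it accordingly.

\begin{thm}[Kielak {\cite[Theorem 5.2]{Kie20}}]\label{kielak}
Let $G$ be a finitely generated RFRS group. Let $C_1\to C_0$ be a complex of free $\Q G$-modules with $C_0$ finitely generated and $H_0(\D(G)\otimes_{\Q G}C_*)=0$. Then there are a finite-index subgroup $H\leqslant G$ and an open set $U=-U\subseteq H^1(H;\R)$, whose closure contains $H^1(G;\R)$, such that
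\[
H_0\big(\novq H\psi\otimes_{\Q H}C_*\big)=0\quad\text{for every }\psi\in U.
\]
\end{thm}

\subsection{Cost and rank gradient}

By an \emph{action} we mean a measure-preserving right action on a standard probability space $(X,\mu)$, and \emph{free} means essentially free. A \emph{graphing} of an action of $G$ is a countable family of pairs $(Y_i,g_i)$, with $Y_i\subseteq X$ measurable and $g_i\in G$, such that the edges $\{y,yg_i\}$ with $y\in Y_i$ make almost every orbit connected. The \emph{cost} of the action is the infimum of $\sum_i\mu(Y_i)$ over all graphings, and $\cost(G)$ is the infimum of the costs of free actions.

\begin{thm}[Gaboriau \cite{Gab00}, {\cite[Corollaires 3.16, 3.23]{Gab02}}]\label{gaboriau}
If $G$ is infinite, then $\cost(G)\geqslant\bt(G)+1$, and $\cost(H)-1=[G:H](\cost(G)-1)$ for every finite-index subgroup $H$.
\end{thm}

A \emph{chain} is a descending sequence of finite-index normal subgroups with trivial intersection. It is \emph{cofinal} (respectively \emph{$p$-cofinal}) if its members form a basis of neighbourhoods of $1$ in the profinite (respectively pro-$p$) topology.

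\begin{thm}[Ab\'ert--Nikolov {\cite[Theorem 1]{AN12}}]\label{abert nikolov}
Let $(G_i)$ be a chain in an infinite finitely generated group $G$. The free action of $G$ on $\varprojlim G/G_i$, with the Haar measure, has cost
\[
1+\lim_{i\to\infty}\frac{d(G_i)-1}{[G:G_i]}.
\]
\end{thm}

By Schreier's inequality, $(d(H)-1)/[G:H]$ does not increase when $H$ is replaced by a subgroup of finite index. So the limit above equals $\RG(G)$ for a cofinal chain, and $\RG(H)=[G:H]\RG(G)$.

\section{Handles}

\subsection{Generalities}

The handle number is finite. Indeed, given $t\in\phi^{-1}(1)$, multiplying generators of $H$ by powers of $t$ produces a finitely generated $A\leqslant\ker\phi$ with $H=\langle A,t\rangle$, and then $k=d(A)$ will do.

\begin{lem}\label{lower bound}
Let $H$ be finitely generated, let $\phi\colon H\to\Z$ be an epimorphism, and put $H_m=\phi^{-1}(m\Z)$.
\begin{enumerate}
\item $\hn(\phi)=0$ if and only if $\ker\phi$ is finitely generated.
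\item There is a constant $c$ such that $d(H_m)\leqslant m\hn(\phi)+c$ for all $m\geqslant1$.
\item $\hn(\phi)\geqslant\bt(H)$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $A$ and $t$ realise $k=\hn(\phi)$. The groups $t^iAt^{-i}$ with $i\in\Z$ generate $\ker\phi$. If $k=0$, then $A=tAt^{-1}$, and so $A=\ker\phi$. Conversely, if $\ker\phi$ is finitely generated, then it can serve as $A$. This proves (1).

The group $H_m$ is generated by $t^m$ and the groups $t^iAt^{-i}$ with $0\leqslant i<m$. Each of the latter with $i>0$ can be generated by the preceding one and $k$ elements of $\ker\phi$. Hence $d(H_m)\leqslant1+d(A)+(m-1)k$, which gives (2). Finally, $m\bt(H)=\bt(H_m)\leqslant d(H_m)$ for all $m$, and (3) follows.
\end{proof}

\subsection{Replacing red edges}

For the rest of this section, $G$ is an infinite finitely generated RFRS group, $S$ is finite, and $T$ is given by Lemma~\ref{black}.

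\begin{prop}\label{replacement}
There exist a finite-index subgroup $H\leqslant G$, an epimorphism $\phi\colon H\to\Z$, an integer $r\geqslant1$, and for every red edge $e$ an integer $\hgt(e)$ and two paths $P^+(e)$, $P^-(e)$ in $\Gamma$ joining the endpoints of $e$, such that
\begin{enumerate}
\item $\hgt(he)=\phi(h)+\hgt(e)$ and $P^\pm(he)=hP^\pm(e)$ for every $h\in H$;
\item every red edge $e'$ of $P^\pm(e)$ satisfies $1\leqslant\pm\big(\hgt(e')-\hgt(e)\big)\leqslant r$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $C_0=\bigoplus_{s\in S\smallsetminus T}\Q G\,e_s$, and let $\zeta\mapsto\bar\zeta$ be the projection $C\to C_0$ that forgets the black edges. Let $C_1$ be a free module mapping onto $\bar Z\leqslant C_0$. By the choice of $T$ we have $H_0(\D(G)\otimes_{\Q G}C_*)=0$, so Theorem~\ref{kielak} provides $H$ and $U$. Since $H^1(G;\R)\neq0$, the open set $U$ contains a non-zero rational character. After rescaling it we obtain an epimorphism $\phi\colon H\to\Z$ such that $\bar Z$ spans both modules $\novq H{\pm\phi}\otimes_{\Q H}C_0$.

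Pick one edge in each of the finitely many $H$-orbits of red edges. Give these edges height $0$, and extend $\hgt$ by (1). They form a $\Q H$-basis of $C_0$. If $e$ is one of them, then
\[
e=\sum_{j=1}^l\lambda_j\bar\zeta_j\qquad\text{with }\lambda_j\in\novq H\phi\text{ and }\zeta_j\in Z.
\]
Each $\bar\zeta_j$ has finite support. So we can truncate $\lambda_j$ to an element $\lambda_j'\in\Q H$ such that $(\lambda_j-\lambda_j')\bar\zeta_j$ involves only edges of positive height. The chain $e-\sum_j\lambda_j'\zeta_j\in C$ has the same boundary as $e$, and all of its red edges have positive height. Lemma~\ref{paths} gives $P^+(e)$. The same argument for $-\phi$ gives $P^-(e)$. We extend $P^\pm$ equivariantly, and $r$ exists because there are finitely many orbits.
\end{proof}

\subsection{Counting handles}

\begin{prop}\label{counting}
For $H$ and $\phi$ as in Proposition~\ref{replacement} we have
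\[
\hn(\phi)\leqslant[G:H]\,(|T|-1).
\]
\end{prop}
\begin{proof}
Let $n=[G:H]$ and $N=\ker\phi$. Pick $t\in\phi^{-1}(1)$ and a finite set $F\subseteq N$ with $H=\langle F,t\rangle$. Let $p\colon\Gamma\to N\backslash\Gamma$ be the covering map. Colours and heights descend to $N\backslash\Gamma$, where there are finitely many red edges of each height. The group $\langle t\rangle$ acts freely on $N\backslash\Gamma$ with finitely many orbits of cells. There are $n$ orbits of vertices and $n|T|$ orbits of black edges.

\smallskip\noindent\textbf{Step 1: a finite window.}
Let $\Gamma_0\subseteq\Gamma$ consist of all vertices, all black edges, and the red edges of height in $[0,r-1]$. If $\hgt(e)=i\geqslant r$, then the red edges of $P^-(e)$ have heights in $[0,i-1]$. If $i<0$, then those of $P^+(e)$ have heights in $[i+1,r-1]$. By induction, the endpoints of every red edge are joined in $\Gamma_0$, and so $\Gamma_0$ is connected.

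We may therefore choose a finite connected subgraph $K\subseteq\Gamma_0$ containing the vertices $1$, $t$, and $F$, such that $W=p(K)$ contains
\begin{itemize}
\item a cell from every $\langle t\rangle$-orbit;
\item all red edges of height in $[0,r-1]$;
\item $p(P^-(e))$ whenever $\hgt(e)=r$, and $p(P^+(e))$ whenever $\hgt(e)=-1$.
\end{itemize}
Put $W_{i,j}=\bigcup_{l=i}^jt^lW$. This graph is connected, since consecutive translates of $W$ share a vertex. Its red edges are precisely those with height in $[i,j+r-1]$.

Identify a $\langle t\rangle$-orbit of cells with $\Z$, and let $a$ and $a'$ be the least and greatest elements of its intersection with $W$. When $j-i\geqslant a'-a$, its intersection with $W_{i,j}$ is the interval $[a+i,a'+j]$. Hence we can fix $q\geqslant1$ so large that
\begin{enumerate}
\item[(a)] $W_{0,q}\cap W_{1,q+1}=W_{1,q}$, and
\item[(b)] $W_{0,q+1}$ is obtained from either of $W_{0,q}$ and $W_{1,q+1}$ by adding exactly one cell from every orbit.
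\end{enumerate}

\smallskip\noindent\textbf{Step 2: the subgroup $A$.}
Let $V\subseteq N\backslash\Gamma$ be a connected subgraph containing $p(t)$. Write $\pi(V)$ for the $N$-stabiliser of the component of $p^{-1}(V)$ containing the vertex $t$. Equivalently, $\pi(V)$ is the image of $\pi_1(V,p(t))$ in the deck group $N$. Put
\[
A=\pi(W_{0,q}),\qquad B=\pi(W_{0,q+1}).
\]
The group $A$ is finitely generated. The component $\widetilde W$ of $p^{-1}(W_{0,q})$ containing $t$ contains $K$, and hence contains $1$ and $F$. It follows that $F\subseteq A$, so $H=\langle A,t\rangle$. It also follows that $t\widetilde W$ is the component of $p^{-1}(W_{1,q+1})$ containing $t$, so $\pi(W_{1,q+1})=tAt^{-1}$. By (a) and van Kampen's theorem, $B=\langle A,tAt^{-1}\rangle$.

\smallskip\noindent\textbf{Step 3: the count.}
Let $V$ be obtained from $W_{0,q+1}$ by deleting the red edges that are not in $W_{0,q}$, that is, those of height $q+r$. For every lift $e$ of a deleted edge we have $p(P^-(e))\subseteq t^qW\subseteq V$. Thus the deletion does not change the vertex sets of the components of the preimage in $\Gamma$. Hence $V$ is connected and $\pi(V)=B$.

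By (b), the graph $V$ is obtained from the connected graph $W_{0,q}$ by adding $n$ vertices and $n|T|$ edges. So $\pi_1(V)$ is the free product of $\pi_1(W_{0,q})$ and a free group of rank $n(|T|-1)$. Therefore $B$ is generated by $A$ and $n(|T|-1)$ further elements.

Now delete instead the red edges of height $0$ from $W_{0,q+1}$. For their lifts $e$ we have $p(P^+(e))\subseteq tW\subseteq W_{1,q+1}$. The same count shows that $B$ is generated by $tAt^{-1}$ and $n(|T|-1)$ further elements.
\end{proof}

\section{Locally indicable groups}

Throughout this section $G$ is locally indicable.

\subsection{Rational expressions}\label{sec expressions}

We write $\oplus$ for the natural (Hessenberg) sum of ordinals. It is commutative, associative, and strictly increasing in each variable, and the ordinals below any $\omega^\alpha$ are closed under it. We write $\varepsilon_\alpha$ for the $\alpha$th fixed point of $\beta\mapsto\omega^\beta$. The ordinals below $\varepsilon_\alpha$ are closed under both $\oplus$ and $\beta\mapsto\omega^\beta$, and $\varepsilon_\alpha\geqslant\alpha$.

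\begin{dfn}[Expressions]
We define formal \emph{expressions} $\xi$ recursively, together with their \emph{values} $[\xi]\in\D(G)$ and their \emph{complexities} $\kappa(\xi)$. Below, $\lambda\in\Q$ and $g\in G$, and $\xi,\eta$ are expressions.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|c}
\text{expression}&\text{value}&\text{complexity}\\ \hline
\lambda&\lambda&1\\
\xi\cdot g&[\xi]g&\kappa(\xi)\\
\xi+\eta&[\xi]+[\eta]&\kappa(\xi)\oplus\kappa(\eta)\\
\xi\eta&[\xi][\eta]&\omega^{\kappa(\xi)\oplus\kappa(\eta)}\\
\xi^{-1}\ \ (\text{if }[\xi]\neq0)&[\xi]^{-1}&\varepsilon_{\kappa(\xi)+1}
\end{array}
\]
The elements $g$ used in building $\xi$ are its \emph{labels}. They generate a finitely generated subgroup $G_\xi$, and $[\xi]\in\D(G_\xi)$.
\end{dfn}

The values form a skew-field containing $\Q G$, so every element of $\D(G)$ is a value.

\begin{dfn}[Homogeneous and tight expressions]
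Let $\phi$ be a homomorphism to $\Z$ from a subgroup containing all the labels in question. The \emph{$\phi$-homogeneous} expressions are those produced by the following rules. Scalars are homogeneous of degree $0$. If $\xi$ and $\eta$ are homogeneous of degrees $i$ and $j$, then $\xi\cdot g$, $\xi\eta$, and $\xi^{-1}$ are homogeneous of degrees $i+\phi(g)$, $i+j$, and $-i$, respectively. If moreover $i=j$, then $\xi+\eta$ is homogeneous of degree $i$.

An expression $\xi$ is \emph{tight} if it is not homogeneous for any non-zero homomorphism $G_\xi\to\Z$.
\end{dfn}

Note that these are properties of expressions, not of their values.

\begin{lem}\label{tight}
For every expression $\xi$ there exist a tight expression $\xi'$ and $g\in G$ with $\kappa(\xi')=\kappa(\xi)$ and $[\xi]=[\xi']g$.
\end{lem}
\begin{proof}
Let ${}^g\xi$ be obtained from $\xi$ by replacing each label $h$ by $ghg^{-1}$. This preserves complexity and tightness, and $[{}^g\xi]=g[\xi]g^{-1}$.

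We argue by induction on the construction of $\xi$. Scalars are tight, and right multiplication by a group element only changes $g$. Suppose that $[\xi]=[\xi']g$ and $[\eta]=[\eta']h$ are as in the statement. Then
\[
[\xi+\eta]=\big[\xi'+\eta'\cdot(hg^{-1})\big]g,\qquad
[\xi\eta]=\big[\xi'\,({}^g\eta')\big]gh,\qquad
[\xi^{-1}]=\big[({}^{g^{-1}}\xi')^{-1}\big]g^{-1},
\]
where the last formula applies when $[\xi]\neq0$. The new expressions have the required complexities. If one of them is $\phi$-homogeneous, then so are the tight expressions from which it is built. Hence $\phi$ kills the labels of those expressions, and their degrees are $0$. The only remaining label is $hg^{-1}$ in the first formula, and equality of the degrees of the two summands gives $\phi(hg^{-1})=0$. So the new expressions are tight.
\end{proof}

\begin{lem}\label{expansion}
Let $\xi$ be an expression with $G_\xi\leqslant H\leqslant G$, and let $\phi\colon H\to\Z$ be an epimorphism. Let $[\xi]=\sum_n[\xi]_n$ be the expansion from \textup{(L2)}.
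\begin{enumerate}
\item If $\xi$ is $\phi$-homogeneous of degree $n$, then $[\xi]=[\xi]_n$.
\item If $\xi$ is not $\phi$-homogeneous, then every $[\xi]_n$ is the value of an expression of complexity less than $\kappa(\xi)$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) is immediate from the definition. We prove (2) by induction on the construction of $\xi$. Since $0$ has the least possible complexity, (1) and (2) together say that every term of $[\xi]$ has an expression of complexity at most $\kappa(\xi)$. Suppose that $\xi$ is not homogeneous; in particular, it is not a scalar.

If $\xi=\eta\cdot g$, then $\eta$ is not homogeneous, and $[\xi]_n=[\eta]_{n-\phi(g)}\,g$.

Let $\xi=\eta+\zeta$, so that $[\xi]_n=[\eta]_n+[\zeta]_n$. If one of $\eta$ and $\zeta$ is not homogeneous, then we conclude by strict monotonicity of $\oplus$. Otherwise they are homogeneous of different degrees, and $[\xi]_n$ is the value of $\eta$, $\zeta$, or $0$. Each of these has complexity less than $\kappa(\eta)\oplus\kappa(\zeta)$.

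Let $\xi=\eta\zeta$. Then one of $\eta$ and $\zeta$ is not homogeneous. The term $[\xi]_n$ is a finite sum of products $[\eta]_i[\zeta]_{n-i}$. Each product has an expression of complexity $\omega^\alpha$ for some $\alpha<\kappa(\eta)\oplus\kappa(\zeta)$. So the sum has an expression of complexity less than $\omega^{\kappa(\eta)\oplus\kappa(\zeta)}$.

Finally, let $\xi=\eta^{-1}$. Then $\eta$ is not homogeneous. Let $[\eta]_l$ be the lowest non-zero term of $[\eta]$. The formula
\[
[\xi]=\sum_{j\geqslant0}\Big(-[\eta]_l^{-1}\sum_{i>l}[\eta]_i\Big)^j\,[\eta]_l^{-1}
\]
shows that $[\xi]_n$ is obtained from scalars, $[\eta]_l^{-1}$, and the terms $[\eta]_i$ by finitely many additions and multiplications. The terms $[\eta]_i$ have expressions of complexity less than $\kappa(\eta)$, so $[\eta]_l^{-1}$ has one of complexity at most $\varepsilon_{\kappa(\eta)}$. All of these complexities lie below $\varepsilon_{\kappa(\eta)+1}=\kappa(\xi)$, and additions and multiplications preserve this bound.
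\end{proof}

\subsection{Indicable actions}

\begin{dfn}
An action of $G$ on $(X,\mu)$ is \emph{indicable} if every non-trivial finitely generated $H\leqslant G$ admits an epimorphism $\phi\colon H\to\Z$ with the following property: for infinitely many $m\geqslant1$ there is a measurable map $\theta\colon X\to\Z/m\Z$ such that
\[
\theta(xh)=\theta(x)+\phi(h)\qquad\text{for all }h\in H\text{ and almost all }x\in X.
\]
\end{dfn}

Since $\phi$ is onto, every fibre of $\theta$ has measure $1/m$.

\begin{lem}\label{actions exist}
The group $G$ admits a free indicable action.
\end{lem}
\begin{proof}
For each of the countably many non-trivial finitely generated $H\leqslant G$, choose an epimorphism $\phi\colon H\to\Z$. For $m\geqslant1$ put
\[
X_{H,m}=\{f\colon G\to\Z/m\Z\mid f(gh)=f(g)+\phi(h)\text{ for all }g\in G,\ h\in H\}.
\]
This is a coset of the compact group $(\Z/m\Z)^{G/H}$. The action $(fg)(g')=f(gg')$ preserves its Haar measure, and $\theta(f)=f(1)$ has the required property. Take the product of all the spaces $X_{H,m}$ and of one free action.
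\end{proof}

\begin{lem}\label{profinite actions}
Let $G$ be finitely generated, and let $(G_i)$ be a chain in $G$. The action on $\varprojlim G/G_i$ is indicable in each of the following cases:
\begin{enumerate}
\item $G$ is residually poly-$\Z$ and the chain is cofinal;
\item $G$ is subgroup separable and the chain is cofinal;
\item $G$ is residually torsion-free nilpotent and the chain is $p$-cofinal.
\end{enumerate}
\end{lem}
\begin{proof}
Let $H\leqslant G$ be non-trivial and finitely generated. Choose a quotient $\rho\colon G\to Q$ with $\rho(H)\neq1$, where $Q$ is poly-$\Z$ in case (1), equal to $G$ in case (2), and torsion-free nilpotent in case (3). Choose an epimorphism $\bar\phi\colon\rho(H)\to\Z$ and put $\phi=\bar\phi\circ\rho$. Let $m$ be arbitrary in the first two cases, and a power of $p$ in the third. Put $L=\bar\phi^{-1}(m\Z)$.

We claim that there is a finite-index normal subgroup $P$ of $Q$, of $p$-power index in case (3), with $P\cap\rho(H)\leqslant L$. In cases (1) and (2) the subgroup $L$ is separable in $Q$, by Mal'cev's theorem \cite{Mal58} and by assumption, respectively. The claim follows since $L$ has finite index in $\rho(H)$.

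In case (3) the subgroup $\rho(H)$ is subnormal in $Q$. So it is enough to check that, for a normal subgroup $M$ of a finitely generated nilpotent group $M'$, the pro-$p$ topology of $M'$ induces that of $M$. The subgroups $M^{p^a}$ generated by $p^a$th powers form a basis of neighbourhoods of $1$ in the pro-$p$ topology of $M$, and they are normal in $M'$. The finite $p$-group $M/M^{p^a}$ embeds in a finite quotient of the residually finite group $M'/M^{p^a}$. That quotient is nilpotent, and we may project it onto its Sylow $p$-subgroup. This proves the claim.

Now $G_i\leqslant\rho^{-1}(P)$ for some $i$, so $\phi$ modulo $m$ descends to the image $\bar H$ of $H$ in $G/G_i$. Choose representatives $g$ of the cosets $g\bar H$ in $G/G_i$, and set $\theta(g\bar h)=\phi(h)$. Composing with the projection $\varprojlim G/G_i\to G/G_i$ gives the required map.
\end{proof}

\subsection{Approximate cancellation}

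The next proposition is the main step. It says that a linear relation over $\D(G)$ can be imitated over $\Q G$, with an error supported on a sparse set.

\begin{prop}\label{cancellation}
Fix an indicable action of $G$ on $(X,\mu)$. Let $c=(c_1,\dots,c_k)$ be a row vector over $\D(G)$ with $c_1=1$. Let $F$ be a finite set of column vectors over $\Q G$ such that $cz=0$ for all $z\in F$, and let $\delta>0$.

Then there is a measurable set $Y\subseteq X$ with $\mu(Y)<\delta$ such that for almost every $x\in X$ there exists a row vector $b$ over $\Q G$ with $b_1=1$ and
\[
xg\in Y\qquad\text{for all }z\in F\text{ and all }g\in\supp(bz).
\]
\end{prop}

The vector $b$ depends on $x$, and we do not require it to do so measurably.

\begin{proof}
Choose expressions $\xi_2,\dots,\xi_k$ with values $c_2,\dots,c_k$. We argue by transfinite induction on the \emph{weight}
\[
\omega^{\kappa(\xi_2)}\oplus\dots\oplus\omega^{\kappa(\xi_k)},
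\]
simultaneously for all $k$, $F$, and $\delta$.

\smallskip\noindent\textbf{Step 1: tight expressions.}
By Lemma~\ref{tight} we can write $c_j=c_j'g_j$, where $g_1=1$ and where each $c'_j$ with $j\geqslant2$ has a tight expression of complexity $\kappa(\xi_j)$. Replace $c$ by $c'$, and each $z$ by $z'=(g_jz_j)_j$. A solution $b'$ of the new problem gives the solution $b=(b'_jg_j)_j$ of the old one, because $bz=b'z'$. So we may assume that every $\xi_j$ is tight.

Let $H$ be generated by all the labels of $\xi_2,\dots,\xi_k$. If $H$ is trivial, then $c$ has rational entries, and we take $b=c$ and $Y=\emptyset$. Assume from now on that $H$ is non-trivial.

\smallskip\noindent\textbf{Step 2: columns over $\Q H$.}
There is a finite non-empty set $E$ of representatives of distinct cosets $Hg$ such that every $z\in F$ can be written as $z=\sum_{g\in E}z^gg$, with $z^g$ a column over $\Q H$. The entries of $c$ lie in $\D(H)$, so (L1) gives $cz^g=0$ for every $g\in E$. Suppose that $Y'$ solves the problem for the columns $z^g$ and the bound $\delta/|E|$. Since $bz=\sum_g(bz^g)g$, the set $Y=\bigcup_{g\in E}Y'g$ solves the original problem. So we may assume that all $z\in F$ have entries in $\Q H$.

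\smallskip\noindent\textbf{Step 3: expansion.}
Let $\phi\colon H\to\Z$ be provided by indicability of the action. For $a\in\Q G$, write $a|_i$ for the part of $a$ supported on the subset $\phi^{-1}(i)$ of $H$. Choose $r\geqslant1$ such that $z_j|_i=0$ whenever $z\in F$ and $|i|>r$. Then choose $m$ and $\theta\colon X\to\Z/m\Z$ as in the definition of indicability, with $2r/m<\delta/2$.

Let $c_j=\sum_ic_{j,i}$ be the expansion from (L2). The set
\[
I=\{(j,i)\mid i<m\text{ and }c_{j,i}\neq0\}
\]
is finite. Form the row vector $\tilde c=(c_{j,i})_{(j,i)\in I}$, whose first entry is $c_{1,0}=1$.

We compare weights using Lemma~\ref{expansion}. A homogeneous $\xi_j$ contributes at most one entry to $\tilde c$, and $\xi_j$ itself is an expression for it. A non-homogeneous $\xi_j$ contributes finitely many entries with expressions of complexity less than $\kappa(\xi_j)$, and so of total weight less than $\omega^{\kappa(\xi_j)}$. The map $\phi$ is non-zero on some $G_{\xi_j}$, and by tightness this $\xi_j$ is not homogeneous. Hence $\tilde c$ has strictly smaller weight than $c$.

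For $z\in F$ and an integer $n<m-r$, form the column
\[
z^{(n)}=\big(z_j|_{n-i}\big)_{(j,i)\in I}.
\]
Only finitely many of these columns are non-zero. If $z_j|_{n-i}\neq0$, then $i\leqslant n+r<m$. Therefore $\tilde cz^{(n)}$ is the whole term of degree $n$ in the expansion of $cz$, and so $\tilde cz^{(n)}=0$. The inductive hypothesis, applied to $\tilde c$, the columns $z^{(n)}$, and $\delta/2$, gives a set $\tilde Y$. Put
\[
Y=\tilde Y\cup\theta^{-1}\big(\{-r,\dots,r-1\}\big).
\]
Then $\mu(Y)<\delta$.

\smallskip\noindent\textbf{Step 4: truncation.}
Take $x\in X$ outside a null set, and let $\tilde b=(\tilde b_{j,i})_{(j,i)\in I}$ be the row provided for $x$ by the inductive hypothesis. Let $L\in\{1,\dots,m\}$ satisfy $\theta(x)+L=0$ in $\Z/m\Z$. Define
\[
b_j=\sum_{i<L,\ (j,i)\in I}\tilde b_{j,i}|_i.
\]
Since $L\geqslant1$ and $\tilde b_{1,0}=1$, we have $b_1=1$. For $z\in F$ the element $bz$ is supported on $H$, and
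\[
(bz)|_n=\sum_{(j,i)\in I,\ i<L}\big(\tilde b_{j,i}|_i\big)\big(z_j|_{n-i}\big).
\]
Let $g\in\supp(bz)$ and $n=\phi(g)$. The sum above vanishes for $n\geqslant L+r$, which leaves two cases.

If $L-r\leqslant n<L+r$, then $\theta(xg)=\theta(x)+n\in\{-r,\dots,r-1\}$, and so $xg\in Y$.

If $n<L-r$, then $z_j|_{n-i}=0$ for $i\geqslant L$, so the condition $i<L$ can be dropped from the sum. Moreover, for $h\in\phi^{-1}(n-i)$ and $g'\in G$, we have $g'h\in\phi^{-1}(n)$ if and only if $g'\in\phi^{-1}(i)$. Hence
\[
(bz)|_n=\big(\tilde bz^{(n)}\big)\big|_n.
\]
Thus $g\in\supp(\tilde bz^{(n)})$, and $xg\in\tilde Y\subseteq Y$.
\end{proof}

\begin{prop}\label{indicable cost}
If $G$ is non-trivial, then every free indicable action of $G$ has cost $\bt(G)+1$.
\end{prop}
\begin{proof}
By Theorem~\ref{gaboriau} we need only prove the upper bound, and we may assume that $\bt(G)<\infty$. Let $S$ be a generating set, let $T$ be given by Lemma~\ref{black}, and let $\delta>0$. Choose numbers $\delta_s>0$ for $s\in S\smallsetminus T$ with sum at most $\delta$.

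Fix $s\in S\smallsetminus T$ and put $\zeta_1=e_s$ and $c_1=1$. By the choice of $T$, there are cycles $\zeta_2,\dots,\zeta_k\in Z$ and elements $c_2,\dots,c_k\in\D(G)$ such that the $e_u$-coordinate of $\sum_jc_j\zeta_j$ vanishes for every $u\in S\smallsetminus T$. Let $z^u$ be the column formed by the $e_u$-coordinates of $\zeta_1,\dots,\zeta_k$. Then $cz^u=0$ for these $u$, and the set
\[
U_s=\{u\in S\smallsetminus T\mid z^u\neq0\}
\]
is finite. Apply Proposition~\ref{cancellation} to $c$ and $\{z^u\mid u\in U_s\}$ to obtain a set $Y_s$ with $|U_s|\,\mu(Y_s)<\delta_s$.

For almost every $x$, let $b$ be the row provided by that proposition. The chain $\sum_jb_j\zeta_j\in C$ has boundary $s-1$. Its $e_u$-coordinate is $bz^u$, so every red edge $ge_u$ in its support satisfies $u\in U_s$ and $xg\in Y_s$. By Lemma~\ref{paths}, the vertices $1$ and $s$ are joined in $\Gamma$ by a path made of black edges and such red edges. The map $g\mapsto xg$ takes this path to a path from $x$ to $xs$.

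It follows that the pairs $(X,u)$ with $u\in T$, together with the pairs $(Y_s,u)$ with $s\in S\smallsetminus T$ and $u\in U_s$, form a graphing. Its total measure is at most $|T|+\delta=\bt(G)+1+\delta$.
\end{proof}

\section{The main results}

\begin{thm}\label{main handles}
Every infinite finitely generated virtually RFRS group has a finite-index subgroup $H$ and an epimorphism $\phi\colon H\to\Z$ with
\[
\hn(\phi)=\bt(H).
\]
Moreover, the subgroups $H_m=\phi^{-1}(m\Z)$ satisfy $d(H_m)=\bt(H_m)+O(1)$.
\end{thm}
\begin{proof}
After passing to a subgroup of finite index, we may assume that the given group $G$ is RFRS. Propositions~\ref{replacement} and~\ref{counting} give $H$ and $\phi$ with
\[
\hn(\phi)\leqslant[G:H]\,(|T|-1)=[G:H]\,\bt(G)=\bt(H).
\]
Lemma~\ref{lower bound}(3) gives the reverse inequality. By Lemma~\ref{lower bound}(2),
\[
\bt(H_m)+1\leqslant d(H_m)\leqslant m\bt(H)+c=\bt(H_m)+c.\qedhere
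\]
\end{proof}

\begin{thm}\label{main cost}
Every infinite countable virtually locally indicable group $G$ satisfies
\[
\cost(G)=\bt(G)+1.
\]
\end{thm}
\begin{proof}
Both $\cost-1$ and $\bt$ are multiplied by the index on passing to a finite-index subgroup, so we may assume that $G$ is locally indicable. Lemma~\ref{actions exist} and Proposition~\ref{indicable cost} give a free action of cost $\bt(G)+1$. By Theorem~\ref{gaboriau}, no free action has smaller cost.
\end{proof}

\begin{thm}\label{main rank}
Let $G$ be an infinite finitely generated group with a finite-index subgroup that is either residually poly-$\Z$, or locally indicable and subgroup separable. Then
\[
\RG(G)=\bt(G).
\]
If $G$ is residually torsion-free nilpotent and $p$ is a prime, then the infimum defining $\RG(G)$ may be taken over normal subgroups of $p$-power index.
\end{thm}
\begin{proof}
Since $\RG$ and $\bt$ are multiplied by the index, we may assume that $G$ itself is residually poly-$\Z$, or locally indicable and subgroup separable. Then $G$ is residually finite, and so has a cofinal chain $(G_i)$. The action on $\varprojlim G/G_i$ is free, and it is indicable by Lemma~\ref{profinite actions}. Proposition~\ref{indicable cost} and Theorem~\ref{abert nikolov} give
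\[
\lim_{i\to\infty}\frac{d(G_i)-1}{[G:G_i]}=\bt(G),
\]
and the left-hand side is $\RG(G)$.

A finitely generated residually torsion-free nilpotent group is residually poly-$\Z$, and is residually a finite $p$-group. So it has a $p$-cofinal chain, and the same argument applies to this chain.
\end{proof}

One consequence is that the growth of first homology along these chains does not depend on the field.

\begin{cor}
Let $G$ be a finitely presented group as in Theorem~\ref{main rank}. Let $(G_i)$ be a cofinal chain or, if $G$ is residually torsion-free nilpotent, a $p$-cofinal one. Then for every field $\K$ we have
\[
\lim_{i\to\infty}\frac{\dim_\K H_1(G_i;\K)}{[G:G_i]}=\bt(G).
\]
\end{cor}
\begin{proof}
We have $\dim_\Q H_1(G_i;\Q)\leqslant\dim_\K H_1(G_i;\K)\leqslant d(G_i)$. After division by the index, the left-hand side tends to $\bt(G)$ by L\"uck's approximation theorem \cite{Luc94}, and so does the right-hand side by Theorem~\ref{main rank}.
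\end{proof}

\section{A residually nilpotent example}

We finish by showing that Theorem~\ref{main handles}, and already Kielak's theorem, cannot be extended to the groups covered by Theorem~\ref{main rank}. We make no claim about finitely presented examples.

\begin{thm}\label{example}
There is a two-generator metabelian residually torsion-free nilpotent group $G$ with $\bt(G)=0$ such that no finite-index subgroup of $G$ maps onto $\Z$ with finitely generated kernel.
\end{thm}
\begin{proof}
Let $f=2x+3y-5$ and $R=\Z[x^{\pm1},y^{\pm1}]/(f)$. Putting $u=x+y-2$, we have $x=1+3u$ and $y=1-2u$ in $R$. This identifies $R$ with
\[
\Z\big[u,(1+3u)^{-1},(1-2u)^{-1}\big]\subseteq\Q[[u]].
\]
Let $G$ be the group of affine maps of $R$ generated by
\[
a\colon z\mapsto xz\qquad\text{and}\qquad b\colon z\mapsto yz+1.
\]
It is infinite and metabelian, hence amenable, and so $\bt(G)=0$. Reduction modulo $u^k$ maps $G$ to the group of maps $z\mapsto\alpha z+\beta$ of $\Q[u]/(u^k)$ with $\alpha\equiv1$ modulo $u$. This is a unipotent group over $\Q$, and these reductions separate the elements of $G$. Thus $G$ is residually torsion-free nilpotent.

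Taking linear parts identifies $G/G'$ with $\langle x,y\rangle\cong\Z^2$. The commutator $aba^{-1}b^{-1}$ is the translation by $x-1$, so $G'$ consists of the translations by elements of $(x-1)R$. Dividing by $x-1$, we identify $G'$ with $R$; conjugation by $a$ and $b$ becomes multiplication by $x$ and $y$.

Let $H\leqslant G$ have finite index, let $\phi\colon H\to\Z$ be an epimorphism, and put $M=H\cap G'$. We first show that $\phi(M)=0$. Choose $n\geqslant1$ with $a^n,b^n\in H$. As $M$ has finite index in $R$, the map $\phi|_M$ extends uniquely to a linear map $\lambda\colon\Q\otimes R\to\Q$. This map is invariant under multiplication by $x^n$ and $y^n$, so it vanishes on the ideal $J=(x^n-1,y^n-1)$.

At a common complex root $u$ of these two polynomials we have $|x|=|y|=1$ and $2x+3y=5$. This forces $x=y=1$, that is, $u=0$, which is a simple root. Hence $J=(u)$ has codimension one in $\Q\otimes R$. The commutator $a^nb^na^{-n}b^{-n}$ lies in $M\cap\ker\phi$ and corresponds to
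\[
(1+x+\dots+x^{n-1})(1+y+\dots+y^{n-1})\equiv n^2\pmod J.
\]
Therefore $\lambda=0$.

It follows that $\ker\phi/M$ is an infinite cyclic subgroup of $\langle x,y\rangle$. Choose a basis $v,w$ of $\langle x,y\rangle$ such that this subgroup lies in $\langle v\rangle$. Suppose that $\ker\phi$ is finitely generated. Then $M$ is a finitely generated module over the group ring of $\ker\phi/M$, and so $R$ is a finitely generated $\Z[v^{\pm1}]$-module. Hence $f$ divides, in $\Z[v^{\pm1}][w^{\pm1}]$, a monic polynomial in $w$. The coefficient of the highest power of $w$ in $f$ must then be a unit of $\Z[v^{\pm1}]$. But it is a sum of distinct powers of $v$ with coefficients in $\{2,3,-5\}$, which is a contradiction.
\end{proof}

\end{document}
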